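\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}

\begin{document}
\title{\bf The maximum of the three-dimensional Ising interface at every temperature below the critical one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Dobrushin interface of the 3D Ising model over an $n\times n$ square has maximal height of order $\log n$ for every $\beta>\beta_c$. This covers the conjectured rough phase, for which the Gaussian free field is the standard model. Outside an arbitrarily small proportion of dyadic scales, the centered height of the tallest excursion of the interface has an exponential right tail, a double exponential left tail and variance of order one. Such results were known at very low temperature. The main new tool is a symmetrization inequality, which reduces exponential moments of the height to those of a bilinear form in independent signs.
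\end{abstract}

\section{Introduction}

Write sites of $\Z^2\times(\Z+\frac12)$ as $v=(x,z)$, and let $\bar v=(x,-z)$. For a finite set $\Lambda\subset\Z^2$, let $\P_{\Lambda,N}$ be the Ising measure on $\Lambda\times(-N,N)$ with weights $\exp(\beta\sum_{u\sim v}\sigma_u\sigma_v)$ and Dobrushin boundary condition $\sigma_v=\sgn z$. Let $\P_\Lambda$ be its limit as $N\to\infty$, and let $\P^+_\Lambda$ be the analogous measure with plus boundary condition. We fix $\beta>\beta_c(\Z^3)$. Positive constants $c,C$ may depend on $\beta$ and may differ between occurrences.

Near $\beta_c$ the minus spins are expected to percolate inside the plus phase, so we locate the interface by means of the Edwards--Sokal coupling. Open each edge with equal spins independently with probability $1-e^{-2\beta}$. Let $\cC^-$ be the set of sites joined by an open path to a minus boundary site, and let $H$ be the maximal height in $\cC^-$. This is the usual maximum of the random-cluster interface.

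We also use a two-sided maximum. Let $S$ be the set of sites with $z>0$ and $\sigma_v=\sigma_{\bar v}$. Two neighbors in $S$ are \emph{linked} if the edge between them or its mirror image is open. An \emph{excursion} is a linked component of $S$ that meets the layer $z=\frac12$. Put
\[
M=\text{the number of layers met by the tallest excursion},
\]
with $M=0$ if there is none. For a configuration $\sigma_{x,z}=\sgn(z-h_x)$ without overhangs or bubbles, $S=\{0<z<|h_x|\}$. Thus $M$ is the Ising counterpart of $\max_x|h_x|$. We write $H_n,M_n$ when $\Lambda=\{1,\dots,n-1\}^2$.

\begin{theorem}\label{thm-main}
For every $\beta>\beta_c$ there are $c,C>0$ such that, for all finite $\Lambda\subset\Z^2$ and integers $k\ge0$,
\begin{equation}\label{eq-main}
\exp\big(-C|\Lambda|e^{-ck}\big)\le\P_\Lambda(M\le k)\le\exp\big(-c|\Lambda|e^{-Ck}\big).
\end{equation}
Both $\P_\Lambda(H>k)$ and the total variation distance between $\P_\Lambda$ and $\P_\Lambda^+$ on the spins above height $k$ are at most $C|\Lambda|^2e^{-ck}$. With probability tending to one, $H_n$ and $M_n$ lie in $[c\log n,C\log n]$.
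\end{theorem}

The second theorem concerns deviations of constant order. Let $m_n$ be the least integer with $\P(M_n\le m_n)\ge\frac12$.

\begin{theorem}\label{thm-tails}
Let $\beta>\beta_c$. For all $n\ge2$ and integers $\lambda\ge0$,
\begin{equation}\label{eq-lower}
\P(M_n>m_n+\lambda)\ge ce^{-C\lambda},\qquad
\P(M_n\le m_n-\lambda)\ge e^{-e^{C\lambda}}\quad\text{if }\lambda\le m_n .
\end{equation}
For every integer $\Gamma\ge C$ there is a set $\mathcal J_\Gamma\subset\mathbb N$, omitting at most $CJ/\Gamma$ elements of $\{1,\dots,J\}$ for each $J$, with the following property. If $j\in\mathcal J_\Gamma$ and $2^j\le n\le2^{j+1}$, then for all integers $i\ge0$,
\begin{equation}\label{eq-upper}
\P\big(M_n>m_n+\Gamma(i+1)\big)\le4^{-i},\qquad
\P\big(M_n<m_n-\Gamma(i+1)\big)\le2^{-4^i}.
\end{equation}
\end{theorem}

Summing the tails gives the next statement.

\begin{cor}
For $n$ as in \eqref{eq-upper}, we have $|\E M_n-m_n|\le C\Gamma$ and $c\le\var M_n\le C\Gamma^2$.
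\end{cor}

We expect \eqref{eq-upper} to hold for all $n$, and also for $H_n$, but we prove neither. Our results do not decide whether the interface is rough.

For the planar discrete Gaussian free field (GFF), tightness of the centered maximum was proved along a subsequence by Bolthausen, Deuschel and Zeitouni \cite{BDZ}, and in full by Bramson and Zeitouni \cite{BZ}. Ding \cite{Ding} found the exponential and double exponential tails, which are our starting point. Convergence in law followed in \cite{BrDZ}. The GFF is an effective model for the surface separating two phases, and one would like to know these facts for that surface itself.

For the Ising interface at large $\beta$, Dobrushin \cite{Dob} proved rigidity, which gives a maximum of size $O(\log n)$. In the same regime, Gheissari and Lubetzky \cite{GL1,GL2} proved a law of large numbers, tightness and Gumbel-type tails for the maximum of the spin interface. Chen and Lubetzky \cite{CL} treated Potts and random-cluster interfaces. All these works rely on low-temperature expansions. Van Beijeren \cite{vB} proved rigidity for $\beta>\beta_c(\Z^2)\approx0.44$. The interface is believed to be rough for $\beta$ between $\beta_c\approx0.22$ and about $0.41$. In that range the Wulff theory \cite{Bod99,CP} controls it on the scale $n$, and we know of no earlier logarithmic bound on its maximum. Recently, Jiang and Lang \cite{JL} proved rigidity for all $\beta>\beta_c$ in dimensions $d\ge4$, and Laslier and Lubetzky \cite{LL} obtained a GFF limit for tilted 3D interfaces at low temperature.

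\section{Proofs}

After an outline, we prove the parts of the theorems that follow from monotonicity. The remaining five subsections bound the right tail in Theorem~\ref{thm-main}.

\subsection{Strategy and tools}

Folding along $z=0$ turns the excursions into a monotone percolation model. This lets us replace the cylinder by an infinite slab of height $2N$, which has mirror symmetries in four horizontal directions. We show that the interface in the slab stays near the middle, except with probability $e^{-cN}$.

To do so, we assign a height to each column and write a height difference as a sum of gradients with weights of order $1/|x|$. The symmetrization inequality allows us to insert a random sign for each line in one direction, and then for each line in another. The result is a bilinear form in the signs, with entries of order $1/(|i|+|j|)$. As in Hilbert's inequality, such a matrix has bounded norm, and this gives exponential moments. Separate arguments control overhangs and thin spikes.

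We use the FKG and Griffiths inequalities and standard properties of the FK-Ising model \cite{Gri}. In zero field, the open edges in a box have law $\phi^1(\cdot\mid\cD)$. Here $\phi^1$ wires all sites with prescribed spin, and $\cD$ is the decreasing event that no open path joins two such sites of opposite spin. All other clusters get independent fair signs. Let $\phi$ be the unique infinite-volume FK measure \cite{Bod06}, and let $\theta=\phi(0\leftrightarrow\infty)>0$.

Distances are in the supremum norm, $Q_r=Q_r(y)$ is the cube of radius $r$ about $y$, and $\av(D)$ is the average spin on a set $D$. We need the following published results.

\begin{theorem}\label{thm-input}
\textup{(i)} \cite[Thm.~3.1]{Pis}, \cite{Bod05}. In a box with sides in $[2K,4K]$, the following holds with probability tending to one as $K\to\infty$, uniformly over FK boundary conditions. Exactly one cluster has diameter at least $K/2$, and it crosses every sub-box with sides $K$ or $K+1$.

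\textup{(ii)} \cite[Cor.~1.4]{DGR}. Under any FK boundary condition on $Q_{2r}$, the law of the edges in $Q_r$ is within $Ce^{-cr}$ of $\phi$ in total variation.

\textup{(iii)} \cite{DP}. Bernoulli site percolation of density close to one on a cube of side $L$ in $\Z^3$ has a cluster containing more than $3/4$ of the sites, except with probability $Ce^{-cL^2}$. If $G$ is a connected subset of the cube and $W$ is a component of its complement, then the sites of $W$ adjacent to $G$ form a $*$-connected set.
\end{theorem}

In (ii), the cited result gives the free and wired cases, and monotone coupling gives the others.

A box with sides at least $K^2$ can be cut into a grid of \emph{cells} with sides $K$ or $K+1$. A cell is \emph{good} if the event in (i) holds in the union of the cell and its $*$-neighbors. The large clusters of adjacent good cells are joined. By \cite{LSS}, for large $K$ the good cells dominate Bernoulli percolation of density as close to one as we wish, under any FK boundary condition.

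\begin{lemma}\label{lem-coarse}
\textup{(a)} Let $\delta>0$. Consider the zero-field Ising model in a box whose boundary sites are plus, minus or free, and a sub-box $D$ with sufficiently large sides. Except with probability $e^{-c(\delta)|D|}$,
\[
\av(D)\le\theta+\delta-2|\cC^-\cap D|/|D|.
\]

\textup{(b)} There is $c>0$ such that, for every interval $J$ and every rectangle $\Delta$ with sides large in terms of $|J|$, the free FK model on $\Delta\times J$ lacks a vertical crossing with probability at most $e^{-c|\Delta|}$.

\textup{(c)} Consider a grid of mesh $\rho$ of boxes with sides $\rho$ or $\rho+1$, each with one marked vertical line. Call a box \emph{plus} if the average spins on the box and on its line are both at least $\theta-\delta$, \emph{minus} if both are at most $-\theta+\delta$, and \emph{irregular} otherwise. For $\delta,\gamma>0$ and large $\rho$, any $k$ given boxes are all irregular with probability at most $\gamma^k$ in the infinite-volume plus state.
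\end{lemma}

\begin{proof}
(a) Cut $D$ into cells, and call a site long if it is joined to the boundary of its cell. The edges in the cells are dominated by independent wired configurations, in which the mean fraction of long sites tends to $\theta$ as $K\to\infty$. The other sites lie in clusters of bounded size with independent signs. By Hoeffding's inequality, except with probability $e^{-c|D|}$ there are at most $(\theta+\delta/2)|D|$ long sites and the other spins sum to at most $\delta|D|/2$. Every site of $\cC^-\cap D$ is long and has spin $-1$.

(b) If $|J|<K^2$, apply finite energy to straight vertical paths. Otherwise split the cells into parallel vertical sheets of length $L$. A sheet with no vertical crossing by good cells has a horizontal $*$-crossing by bad cells. In the Bernoulli model this has probability at most $2^{-L}$ for large $L$, independently over sheets.

(c) Fix a large $K$. By the ergodic theorem and Theorem~\ref{thm-input}(i), the following event has $\phi$-probability tending to one as $\rho\to\infty$. One cluster of the tripled box occupies a fraction within $\delta/4$ of $\theta$ of both the box and its line, and the remaining sites, apart from a fraction $\delta/4$, lie in clusters of diameter less than $K$. By Theorem~\ref{thm-input}(ii), the same holds given the edges at distance more than $C\rho$. Given all edges, the small clusters contribute to each average a centered variable of variance $O(K^3/\rho)$, independently for distant boxes. Finally, among $k$ boxes one can choose $ck$ at mutual distances more than $C\rho$.
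\end{proof}

\subsection{Folding and the centered tails}

Let $\P^b_{\Lambda,N}$ be $\P_{\Lambda,N}$ with the extra weight $\exp\sum_{z>0}b_v(\sigma_v-\sigma_{\bar v})$, where $b_v\in[0,\infty]$. In the upper half-space put $s_v=(\sigma_v+\sigma_{\bar v})/2$ and $t_v=(\sigma_v-\sigma_{\bar v})/2$. The next lemma combines the folding of \cite{vB} with the two-replica clusters of \cite{CMR}. A similar representation is used in \cite{JL}.

\begin{lemma}\label{lem-fold}
Under $\P^b_{\Lambda,N}$, the set $S$ together with its links is positively associated and stochastically decreasing in $b$. Moreover,
\begin{equation}\label{eq-link}
\P(u,v\text{ lie in one linked component})=\E s_us_v=\tfrac12\big(\cov(\sigma_u,\sigma_v)+\cov(\sigma_u,\sigma_{\bar v})\big).
\end{equation}
\end{lemma}

\begin{proof}
Absorb the boundary condition into $b$. The weight of a configuration is proportional to
\[
\exp\Big(2\beta\sum_{u\sim v}(s_us_v+t_ut_v)+2\sum_v b_vt_v+2\beta\sum_{z=1/2}s_v^2\Big).
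\]
Hence $S$ has weight $Z_0(S)Z_b(S^c)e^{2\beta|S\cap\{z=1/2\}|}$, where $Z_b(T)$ is the Ising partition function on $T$ with coupling $2\beta$ and field $2b$. For $v\notin T$,
\[
\frac{Z_b(T\cup\{v\})}{Z_b(T)}=2\Big\langle\cosh\Big(2b_v+2\beta\sum_{u\in T,\,u\sim v}\sigma_u\Big)\Big\rangle_T .
\]
By Griffiths' inequalities this increases with $T$ and $b$. So $S$ satisfies the FKG lattice condition, and it decreases in $b$ by Holley's criterion. Given $S$, the links form the free FK model of the Ising spins $s$ on $S$. This model is associated and increases with $S$, which proves the first assertion and the first equality. The second equality follows from the symmetry $\sigma_v\mapsto-\sigma_{\bar v}$.
\end{proof}

Put $\Psi_\Lambda(k)=-\log\P_\Lambda(M\le k)$, and write $\Psi_n$ for the square. Removing sites amounts to setting $b=\infty$ there. Removing a central cross from the square of side $2n$ leaves four independent squares of side $n$. Therefore
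\begin{equation}\label{eq-super}
\Psi_{n+1}\ge\Psi_n,\qquad\Psi_{2n}\ge4\Psi_n .
\end{equation}

\begin{lemma}\label{lem-energy}
We have $c|\Lambda|\le\Psi_\Lambda(0)\le C|\Lambda|$, and $\Psi_\Lambda(k)\le C\Psi_\Lambda(k+1)$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Let $W_k$ be the set of sites of $S$ in the $k$th layer that are joined to the first layer by links within the first $k$ layers. Then $M\le k$ exactly when no site of $W_k$ is linked to the site above it. For $k=0$ take $W_0=\Lambda$, and interpret a link as the presence of the first site of the column in $S$.

Given the configuration in $|z|<k$, reveal these $|W_k|$ links one at a time. Each has conditional probability in $[c,1-c]$, and each link present contributes a site to $W_{k+1}$. Thus
\[
\E c^{|W_k|}\le\P(M\le k)\le\E(1-c)^{|W_k|},\qquad
\P(M\le k+1)\le\E(1-c^2)^{|W_k|}.
\]
Jensen's inequality gives $\P(M\le k)\ge\P(M\le k+1)^C$.
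\end{proof}

Iterating the lemma proves the second inequality in \eqref{eq-main}.

\begin{proof}[Proof of Theorem~\ref{thm-tails}, given \eqref{eq-main}]
We have $\Psi_n(m_n)\le\log2$, and $\Psi_n(m_n-1)>\log2$ if $m_n\ge1$. So \eqref{eq-lower} follows from Lemma~\ref{lem-energy}.

For \eqref{eq-upper} we use the idea of Dekking and Host \cite{DH}, as in \cite{BDZ}. The sequence $\mu_j=m_{2^j}$ is nondecreasing, and $0\le\mu_j\le Cj$ by \eqref{eq-main}. Let $\mathcal J_\Gamma$ consist of those $j$ for which $|\mu_i-\mu_j|\le\Gamma|i-j|$ for all $i\ge0$. If $\Gamma\ge2C$, each omitted $j\le J$ is an endpoint of an interval $I\subset[0,2J]$ over which $\mu$ increases by more than $\Gamma|I|$. By Vitali's covering lemma, there are at most $C\mu_{2J}/\Gamma$ such $j$.

Let $j\in\mathcal J_\Gamma$ and $2^j\le n\le2^{j+1}$. Then $\mu_{j+1+i}\le m_n+\Gamma(i+1)$, and \eqref{eq-super} gives $\Psi_n(\mu_{j+1+i})\le4^{-i}\log2$. This bounds the right tail. For $i\le j$ we have $m_n-\Gamma(i+1)\le\mu_{j-i}$, and \eqref{eq-super} gives $\P(M_n<\mu_{j-i})\le2^{-4^i}$. For $i>j$ the left tail event is empty.
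\end{proof}

\subsection{A symmetrization inequality}

Consider the slab $\Z^2\times(-N,N)$ with plus spins above, minus spins below and field $\eps\sgn z$, where
\[
\eps=\eps_N=e^{-\alpha N}.
\]
We choose $\alpha>0$ in Proposition~\ref{prop-plus}. Until then $N$ is large in terms of $\alpha$, and no constant depends on $\alpha$. Let $\nu$ be the minimal Gibbs measure of the slab. It is the increasing limit of the measures $\nu_\Lambda$ with minus spins on the sides, and it is invariant under all symmetries of $\Z^2$. In this and the next two subsections, $\E$ refers to $\nu$ and to any independent random signs.

Fix $u\in\{(1,0),(0,1),(1,1),(1,-1)\}$, and let $X_t$ be the configuration above the line $\{x:u\cdot x=t\}$. Then $(X_t)_{t\in\Z}$ is a Markov chain. We recall the argument, which is due to F\"ollmer \cite{Fol}. Let $\nu^\xi$ be the increasing limit of the $\nu_\Lambda$ conditioned to agree with $\xi$ above the part of the line in $\Lambda$. It is a product measure over the two sides. For increasing local $F$ we have
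\[
\nu(F\mid X_t)\ge\nu^{X_t}(F),\qquad
\nu_\Lambda(F)\le\nu_\Lambda(\nu^{X_t}(F))\le\nu(\nu^{X_t}(F)).
\]
Letting $\Lambda\uparrow\Z^2$ shows that the first inequality is an equality almost surely.

The next lemma was suggested by the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}.

\begin{lemma}\label{lem-sym}
For finitely many $t$, let $D_t$ be a bounded function of $(X_{t-1},X_t,X_{t+1})$ that is odd under reflection in the line $u\cdot x=t$. If $\zeta_t$ are independent fair signs, then
\[
\E\exp\sum_tD_t\le\E\exp\Big(8\sum_t\zeta_tD_t\Big).
\]
\end{lemma}

\begin{proof}
Put $w_t=(1+\tanh D_t)^{1/2}$. By oddness, $\E(w_t^2\mid X_t)=1$. The conditional Cauchy--Schwarz inequality and the Markov property give
\[
|\E f(X_{t-1})\,w_t\,g(X_{t+1})|\le\E\sqrt{\E(f^2\mid X_t)\,\E(g^2\mid X_t)}\le\|f\|_2\|g\|_2 .
\]
So $w_t$ defines a contraction from $L^2(X_{t+1})$ to $L^2(X_{t-1})$. Composing these contractions over $t$ of one parity gives $\E\prod w_t\le1$. Since $e^{D_t}=w_t^2\cosh D_t$, it follows that, for $t$ of one parity,
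\[
\E e^{\sum D_t/4}\le\Big(\E\prod w_t\Big)^{1/2}\Big(\E\prod\sqrt{\cosh D_t}\Big)^{1/2}\le\Big(\E\prod\cosh D_t\Big)^{1/4}.
\]
Combine the two parities by Cauchy--Schwarz and use $\cosh\ge1$. Over all $t$, this gives $\E e^{\sum D_t/8}\le\E\prod\cosh D_t=\E e^{\sum\zeta_tD_t}$. Now replace $D_t$ by $8D_t$.
\end{proof}

We also need the chessboard estimate \cite{FILS} in infinite volume; compare \cite{HP}. A \emph{$\rho$-block} is a translate of $\{0,\dots,\rho\}^2$ by an element of $\rho\Z^2$. For a function $f\ge0$ of the spins above one block, let $f_b$ be its copy above the block $b$, obtained by successive reflections. Define
\[
\|f\|=\limsup_\Delta\Big(\E\prod_{b\subset\Delta}f_b\Big)^{1/\#\{b\subset\Delta\}},
\]
where $\Delta$ is a rectangle of blocks with both sides tending to infinity. For finitely many distinct blocks $b$ and such functions $f^{(b)}$,
\begin{equation}\label{eq-chess}
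\E\prod_bf^{(b)}_b\le\prod_b\|f^{(b)}\|.
\end{equation}
Indeed, a bounded nonnegative function of a strip defines a positivity preserving operator $T$ on $L^2(X_0)$, and its mirror image defines $T^*$. The expectation of a product over strips is at most the product of the operator norms. For bounded $g$ with $\|g\|_2=1$,
\[
\|Tg\|_2^{2m}\le\langle g,(T^*T)^mg\rangle\le\|g\|_\infty^2\langle1,(T^*T)^m1\rangle .
\]
So the norm of $T$ is at most $\liminf_m\langle1,(T^*T)^m1\rangle^{1/2m}$. Applying this in the two coordinate directions in turn proves \eqref{eq-chess}. Expanding products and using \eqref{eq-chess} gives $\|f+g\|\le\|f\|+\|g\|$. We identify events with their indicators.

\subsection{Upper bound on the gradients}

Define the \emph{height} $h_x$ as the least $j\in\{-N,\dots,N\}$ that minimizes $\sum_{-N<z<j}\sigma_{x,z}$. In column $x$, every interval with lower end $h_x$ has nonnegative spin sum, and every interval with upper end $h_x$ has nonpositive sum. A large gradient therefore requires the phases to appear in the wrong order. We first bound the cost of this.

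\begin{lemma}\label{lem-inv}
There are $\rho_0,c>0$ such that the following holds for $\rho\ge\rho_0$. Let $x,x'$ lie in a $\rho$-block $b$. Let $I,I'\subset(-N,N)$ be disjoint intervals of $\rho^4$ layers each, with $I$ below $I'$. Then
\[
\big\|\{\av(x\times I)\ge-\theta/2,\ \av(x'\times I')\le\theta/2\}\big\|\le e^{-c\rho^2}.
\]
\end{lemma}

\begin{proof}
Fix a small $\delta\le\theta/4$. Cut each of $b\times I$ and $b\times I'$ into $\rho^3$ boxes of height $\rho$, marked by the lines above $x$ and $x'$ respectively. On the event in question, one of two things happens. Either a fraction at least $\theta/8$ of one stack is irregular, or there are a plus box $b\times J$ in the lower stack and a minus box $b\times J'$ in the upper one.

Changing the boundary condition and removing the field shows that
\begin{equation}\label{eq-compare}
\nu(E)\le e^{C|\Delta|+CN|\partial\Delta|}\,\P^+_{\Z^2}(E)\qquad\text{for events $E$ in }\Delta\times(-N,N),
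\end{equation}
where $\P^+_{\Z^2}$ is the plus state. By Lemma~\ref{lem-coarse}(c), the first alternative has norm at most $2e^{C\rho^2}(2\gamma^{\theta/8})^{\rho^3}\le e^{-\rho^3}$, for small $\gamma$ and large $\rho$.

In the second alternative there are $\rho^6$ choices of $J,J'$. Fix one. Repeating the event over a large rectangle $\Delta$ forces
\begin{equation}\label{eq-sheets}
\av(\Delta\times J)\ge\theta-2\delta,\qquad\av(\Delta\times J')\le-\theta+2\delta .
\end{equation}
It suffices to bound the probability of \eqref{eq-sheets} by $e^{-c|\Delta|}$, with $c$ independent of $\rho$ and $N$. At the cost of a factor $\exp(CN|\partial\Delta|+C\eps N|\Delta|)$, we may remove the field and make the sides free. The edges then have law $\phi^1(\cdot\mid\cD)$, where $\cD$ says that top and bottom are disconnected.

Apply Lemma~\ref{lem-coarse}(a) and its spin-flipped version. Except with probability $e^{-|\Delta|}$, \eqref{eq-sheets} implies that two events hold for some $z\in J$ and $z'\in J'$:
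\begin{itemize}
\item[$E_1$:] at most $2\delta|\Delta|$ sites of layer $z$ are joined to the bottom within heights $\le z$;
\item[$E_2$:] at most $2\delta|\Delta|$ sites of layer $z'$ are joined to the top within heights $\ge z'$.
\end{itemize}
On $E_1$, closing the vertical edges above these sites produces $\cD$. Hence $\phi^1(\cD)\ge e^{-C\delta|\Delta|}\phi^1(E_1)$.

Given $E_1$, the edges at heights $\ge z'$ dominate the free FK model, and $E_2$ is decreasing. On $E_2$, closing the edges at no more than $2\delta|\Delta|$ sites of layer $z'$ destroys every crossing from that layer to the top. Sum over the choice of these sites and use Lemma~\ref{lem-coarse}(b). This gives $\phi^1(E_2\mid E_1)\le e^{(C\delta\log(1/\delta)-c)|\Delta|}$. For small $\delta$ we conclude that $\phi^1(E_1\cap E_2\mid\cD)\le e^{-c|\Delta|/2}$. The $\rho^2$ choices of $z,z'$ are negligible as $\Delta$ grows.
\end{proof}

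\begin{lemma}\label{lem-grad}
There are $c_0,C_0>0$ with the following property. For finitely many edges $e$ of $\Z^2$, let $\varphi_e\ge0$ be a nondecreasing function on $[0,\infty)$ with $\varphi_e(t)\le c_0(t/N+1/\log N)$. Then
\[
\log\E\exp\sum_e\varphi_e(|\nabla_eh|)\le C_0\sum_e\sup_{t\ge0}\frac{\varphi_e(t)}{(1+t)^9}.
\]
\end{lemma}

\begin{proof}
Let $\rho_i=2^i$ and $t_i=2\rho_i^4$ for $i\ge i_0$, where $i_0$ is a large constant. For a $\rho_i$-block $b$, let $G_i(b)$ be the event that the oscillation of $h$ on $b$ lies in $[t_i,t_{i+1})$. We claim that
\begin{equation}\label{eq-G}
\|G_i\|\le e^{-c\rho_i^2}.
\end{equation}
Let $G_{i,j}$ be the part of $G_i$ on which $h=j$ at the center of the block. On this event there are $x,x'$ in the block with $h_{x'}\ge h_x+2\rho_i^4$. The quadruple $(x,x',h_x,h_{x'})$ has at most $C\rho_i^{12}$ possible values. Apply Lemma~\ref{lem-inv} to the intervals just above $h_x$ and just below $h_{x'}$. This gives $\|G_{i,j}\|\le C\rho_i^{12}e^{-c\rho_i^2}$.

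If $G_i$ holds in all $n$ blocks of a rectangle, the central heights of adjacent blocks differ by less than $2t_{i+1}$. So there are at most $(2N+1)(4t_{i+1})^n$ possible arrays of central heights. Applying \eqref{eq-chess} to each array and letting the rectangle grow proves \eqref{eq-G}.

For each edge $e$ choose nested $\rho_i$-blocks $b_i(e)$ containing it. By considering the largest $i$ for which the oscillation on $b_i(e)$ is at least $t_i$, we get
\[
\varphi_e(|\nabla_eh|)\le\varphi_e(t_{i_0})+\sum_{i:\,t_i\le2N}\varphi_e(t_{i+1})\mathbf 1_{G_i(b_i(e))}.
\]
Use H\"older's inequality over $i$, with $1/p_i=c_1(t_{i+1}/N+1/\log N)$. These numbers sum to at most one if $c_1$ is small. Put $w_b=\sum_{e:b_i(e)=b}\varphi_e(t_{i+1})$, so that $p_iw_b\le4c_0\rho_i^2/c_1$. By \eqref{eq-chess} and \eqref{eq-G}, for small $c_0$ the contribution of scale $i$ to the logarithm is at most
\[
\frac1{p_i}\sum_b(e^{p_iw_b}-1)\|G_i\|\le e^{-c\rho_i^2/2}\sum_e\varphi_e(t_{i+1}).
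\]
Summing over $i$ proves the lemma.
\end{proof}

\subsection{Upper bound on averaged heights}

Write $h(B)$ for the average of $h$ over $B\subset\Z^2$. The next estimate has the same form as for the GFF, and it is the core of the proof.

\begin{prop}\label{prop-gauss}
For each $\eta>0$ there is $\lambda>0$ such that the following holds for large $N$. If $B$ is a square of side $r_0\ge\eta N$, $v\in2\Z^2$ and $R\ge\max(|v|,2)$, then
\[
\E\exp\big(\lambda|h(B+v)-h(B)|\big)\le R^C .
\]
\end{prop}

\begin{proof}
\emph{Reduction to a bilinear form.} Choose a uniform point $w$ on the segment of length $|v|$ that is perpendicular to $v$ and centered at $v/2$. Join $0$ to $v$ by a path in $2\Z^2$ that follows the segments $[0,w]$ and $[w,v]$. An edge at distance $d$ from $\{0,v\}$ is used $O(1/(1+d))$ times on average. Telescope $h$ along this path, and average over $w$ and over starting points in $B$. This writes $h(B+v)-h(B)$ as a sum of four terms, one for each endpoint and each direction. Up to a constant factor and a symmetry of $\Z^2$, each term has the form
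\[
\Sigma=\sum_{|x|\le CR}a(x)(h_{x+e_1}-h_{x-e_1}),\qquad|a(x)|\le\frac1{r_0+|x|}.
\]
By H\"older's inequality, it suffices to show that $\E e^{\lambda\Sigma}\le R^C$ for small $\lambda$.

Lemma~\ref{lem-sym} inserts signs $\zeta_{x_1}$ into $\Sigma$, at the price of a factor $8$. Next write
\[
h_{x+e_1}-h_{x-e_1}=(h_{x+e_1}-h_{x+e_2})+(h_{x+e_2}-h_{x-e_1}).
\]
Each bracket is odd under one of the two diagonal reflections through $x$. Separate the two resulting sums by Cauchy--Schwarz, and apply Lemma~\ref{lem-sym} to each, conditionally on $\zeta$. This inserts new signs $\zeta'_{x_1\mp x_2}$. Split each bracket into two gradients along edges at $x$, again by Cauchy--Schwarz.

In the coordinates $(i,j)=(x_1,x_1\mp x_2)$, it remains to bound
\begin{equation}\label{eq-bilinear}
\E\exp\sum_{i,j}A_{ij}\zeta_i\zeta'_j,\qquad A_{ij}=\kappa\,a_{ij}Y_{ij},\quad\kappa=256\lambda .
\end{equation}
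Here the $Y_{ij}$ are gradients of $h$ along distinct edges, and they are independent of the signs.

\emph{Decomposition of the matrix.} Let $L_p=2^pr_0$, $I_0=\{|i|\le L_0\}$ and $I_p=\{L_{p-1}<|i|\le L_p\}$. Only indices $p<P$ matter, where $P\le C\log R$. On $I_p\times I_q$, write $L=\max(L_p,L_q)$. This rectangle has at most $9L_pL_q$ entries, and $|a_{ij}|\le4/L$ on it.

Let $U_1$ be the sum of $|A_{ij}|$ over the entries with $|Y_{ij}|>L^{1/4}$. If $8\kappa\le c_0\eta$, Lemma~\ref{lem-grad} applies to $\varphi(t)=8\kappa tL^{-1}\mathbf 1_{t>L^{1/4}}$. Each entry contributes at most $CL^{-3}$ to the bound, so $\E e^{2U_1}\le C$.

Put $T_{pq}=\sum_{I_p\times I_q}\min(|Y_{ij}|,L^{1/4})^2$ and $C_1=18C_0+1$. Call $(p,q)$ heavy if $T_{pq}>C_1L_pL_q$. Let $U_2$ be the sum of $|A_{ij}|$ over the entries of heavy rectangles not counted in $U_1$. By Cauchy--Schwarz, a heavy rectangle contributes at most $12\kappa T_{pq}/L$. So, if $24\kappa\le1$,
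\[
e^{2U_2}\le\prod_{p,q}\Big(1+\exp\big(2T_{pq}/L-C_1\min(L_p,L_q)\big)\Big).
\]
Expand the product and apply Lemma~\ref{lem-grad} to each term. This is allowed because $2L^{-1/2}\le c_0/\log N$. We obtain
\[
\E e^{2U_2}\le\prod_{p,q}\big(1+e^{-\min(L_p,L_q)}\big)\le e^{CP}.
\]

\emph{The remaining entries.} Let $A'$ be the matrix of the entries counted in neither $U_1$ nor $U_2$. Its $(p,q)$ block has Hilbert--Schmidt norm at most $4\kappa\sqrt{C_1}\,2^{-|p-q|/2}$. For small $\kappa$, Schur's test gives $\|A'\|_{\rm op}\le\frac12$, and also $\|A'\|_{\rm HS}^2\le P$. Since $\cosh t\le e^{t^2/2}$, replacing the signs by standard Gaussians increases the exponential moment. Thus, for each fixed spin configuration,
\[
\E_{\zeta,\zeta'}\exp\sum A'_{ij}\zeta_i\zeta_j'\le\det(1-A'A'^{\mathsf T})^{-1/2}\le e^{\|A'\|^2_{\rm HS}}\le e^P .
\]
Hence \eqref{eq-bilinear} is at most $e^P\,\E e^{U_1+U_2}\le R^C$.
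\end{proof}

The proposition says that the interface is nearly flat over exponentially large distances. On such distances the weak field determines its position. The next proof is a version of the log-concavity argument for random surfaces in \cite{She}.

\begin{lemma}\label{lem-pin}
For a square $\Delta$ of side $R$ and an integer $1\le\ell\le N$,
\[
\E\exp\Big(-2\eps\sum_{v\in\Delta\times(0,\ell)}\sigma_v\Big)\le e^{CRN}.
\]
\end{lemma}

\begin{proof}
Consider configurations on $\Delta\times(\Z+\frac12)$, with free sides, that are minus below height $a$ and plus above height $b$. Give a weight $e^{-2\beta}$ to each edge with unequal spins, and a weight $e^{-2\eps}$ to each site with $\sigma\ne\sgn(z-j)$. Let $Z(a,j,b)$ be the partition function. Up to a factor $e^{CRN}$, the expectation equals $Z(-N,\ell,N)/Z(-N,0,N)$.

Let $\sigma$ and $\sigma'$ be weighted with parameters $(-N,\ell,N)$ and $(-N+\ell,0,N+\ell)$. The product of their weights is at most that of $\sigma\vee\sigma'$ and $\sigma\wedge\sigma'$ with parameters $(-N,0,N)$ and $(-N+\ell,\ell,N+\ell)$. Indeed, the constraints are satisfied, and neither the number of unequal edges nor the number of penalized sites increases. The four functions theorem \cite{AD} and vertical translation give
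\[
Z(-N,\ell,N)\,Z(-N,-\ell,N)\le Z(-N,0,N)^2 .
\]
The two factors on the left are equal by symmetry.
\end{proof}

\begin{prop}\label{prop-plus}
For every $\delta\in(0,\theta)$ there are $\alpha,c>0$ such that, for large $N$, every cube $Q\subset\Z^2\times(N/20,N)$ of side at least $N/200$ satisfies $\nu(\av(Q)<\theta-\delta)\le e^{-cN}$.
\end{prop}

\begin{proof}
Fix $\eta$ small in terms of $\delta$. Let $r_0=2\lceil\eta N/2\rceil$ and $R=r_0\lceil e^{2\alpha N}\rceil$. Take a square $\Delta$ of side $R$ containing the base of $Q$, and tile it by squares $B$ of side $r_0$. Let $B_0$ be one of the tiles. Put $\rho=\lfloor N^{1/16}\rfloor$ and $\ell=\rho^4$. Call a column $x$ \emph{inverted} if the event of Lemma~\ref{lem-inv} holds with $x'=x$ for some $I,I'$.

For each tile $B$, the following three statements hold except with probability $R^Ce^{-c(\eta)N}$.
\begin{enumerate}
\item $|h(B)-h(B_0)|\le\eta N$. This follows from Proposition~\ref{prop-gauss}.
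\item The average of $|h_x-h(B)|$ over $B$ is at most $C\eta N$. Indeed, Lemma~\ref{lem-grad} with $\varphi(t)=c_0t/N$ gives $\sum_{e\subset B}|\nabla_eh|\le Cr_0^2$, except with probability $e^{-r_0^2/N}$. Now use the $\ell^1$ Poincar\'e inequality.
\item At most $\eta|B|$ columns of $B$ are inverted. Indeed, the event that a $\rho$-block contains an inverted column has norm at most $CN^2\rho^2e^{-c\rho^2}\le e^{-c\rho^2/2}$. By \eqref{eq-chess} and a union bound over sets of blocks, the statement fails with probability at most $e^{-c\eta r_0^2}$.
\end{enumerate}
Choose $\alpha$ so small that all three hold for all tiles, except with probability $e^{-cN}$. Then, in each tile, all but a fraction $C\eta$ of the columns are not inverted and satisfy $|h_x-h(B_0)|\le N/100$. Call these columns typical.

Suppose that $h(B_0)\ge N/50$. A typical column then has $h_x\ge2\ell$, and hence $\av(x\times(0,\ell))<-\theta/2$. So $\av(\Delta\times(0,\ell))\le-\theta/4$. By Lemma~\ref{lem-pin}, this has probability at most $\exp(CRN-\eps\theta\ell R^2/2)\le e^{-N}$.

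We may therefore assume that $h(B_0)<N/50$. In a typical column, every interval of $\ell$ layers above $N/20$ then has average spin greater than $\theta/2$. Cover all but a fraction $o(1)$ of $Q$ by a grid of cubes of side $\ell$, and classify them as in Lemma~\ref{lem-coarse}(c) with precision $\delta/2$. There are at least $cN^{9/4}$ of them, whereas \eqref{eq-compare} costs only $e^{CN^2}$ for events in $Q$. So, except with probability $e^{-N}$, at most a fraction $\eta$ of them are irregular.

In a minus cube, at least a fraction $\theta/4$ of the columns are not typical. Hence at most a fraction $C\eta$ of the cubes are minus. It follows that $\av(Q)\ge\theta-\delta/2-C\eta-o(1)\ge\theta-\delta$.
\end{proof}

\subsection{Upper bound on spikes}

Averages do not detect thin parts of the interface. We exclude these by an isoperimetric iteration of De Giorgi's type. Related arguments for Ising interfaces appear in \cite{BI}.

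\begin{lemma}\label{lem-spike}
There is $\delta\in(0,\theta)$ such that the zero-field Ising model on $Q_r$, with arbitrary boundary spins, satisfies
\[
\P\big(\cC^-\cap Q_{r/4}\ne\emptyset,\ \av(Q_r)\ge\theta-\delta\big)\le Ce^{-cr}.
\]
\end{lemma}

\begin{proof}
We choose a large cell size $K$, then small constants $\kappa,\delta_1$, and finally $\delta$. By Lemma~\ref{lem-coarse}(a), we may assume that $|\cC^-\cap Q_r|\le\delta|Q_r|$. For integers $s\in[r/3,r)$, let $A_s=\cC^-\cap(Q_s\setminus Q_{s-1})$.

For any set $A$ and any event $E$ determined by the edges within $Q_s$, we claim that
\begin{equation}\label{eq-cut}
\P(A_s=A,\ E)\le e^{C|A|}\sup_\pi\phi^\pi_{Q_s}(E),
\end{equation}
where $\pi$ ranges over FK boundary conditions. Call the other edges exterior. Let $\cD'\subset\cD$ be the event that no open exterior path joins a minus boundary site to $Q_s$ or to a plus boundary site. Let $\cD_A$ be the event that $\cD'$ holds once the exterior edges at $A$ are closed. Then $\cD_A$ depends only on exterior edges, and it contains $\cD\cap\{A_s=A\}$. Finite energy gives $\phi^1(\cD_A)\le e^{C|A|}\phi^1(\cD)$, and \eqref{eq-cut} follows.

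Cut $Q_s$ into cells. The \emph{giant}, if it exists, is the component of good cells containing more than $3/4$ of all cells. The components of its complement are \emph{holes}. The \emph{rim} of a hole consists of its cells adjacent to the giant. These cells are bad, and they are $*$-connected by Theorem~\ref{thm-input}(iii).

A hole with a rim of $m$ cells has at most $Cm^{3/2}$ cells, by the isoperimetric inequality in a box. Its diameter is at most $4m$ cells. Indeed, the rim lies in a box of side $m$. If $m$ is less than a quarter of the side of the grid, the complement of that box is connected and meets the giant, so it misses the hole.

Let $m(A)$ be the total size of the rims of the holes meeting $A$. For a hole containing a given site, there are at most $C^m$ possible rims of size $m$. Any $m$ given cells are all bad with probability at most $\gamma^m$, where $\gamma\to0$ as $K\to\infty$. Distinct holes have disjoint rims. So, under every $\phi^\pi_{Q_s}$,
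\[
\E\big[e^{m(A)};\text{ the giant exists}\big]\le\Big(\sum_{m\ge0}(Ce\gamma)^m\Big)^{|A|}\le2^{|A|}.
\]
For $u\le1$, there are at most $\exp(Cr^2u^{7/8})$ sets $A$ of size $ur^2$. Sum \eqref{eq-cut} over $A$ and $s$, using also the first part of Theorem~\ref{thm-input}(iii). Except with probability $Ce^{-cr}$, the following then holds for all $s$ and all $u\le\delta_1$:
\begin{equation}\label{eq-rim}
\text{if }|A_s|\le ur^2,\text{ then the giant exists and }m(A_s)\le Cr^2u^{7/8}+\kappa r .
\end{equation}

The rest of the proof is deterministic. Suppose that $|A_s|\le ur^2$ with $u\le\delta_1$. The giant carries an open cluster of at least $cr^3$ sites, which is disjoint from $\cC^-$ if $\delta$ is small. Any open path in $Q_s$ of diameter at least $K$ that visits the giant belongs to this cluster. Every site of $\cC^-\cap Q_s$ is joined to $A_s$ within $Q_s$. It therefore lies within distance $K$ of $A_s$, or in a hole meeting $A_s$. If $u\ge r^{-6/5}$, then \eqref{eq-rim} gives
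\[
|\cC^-\cap Q_s|\le C(r^2u^{7/8}+r)^{3/2}\le Cr^3u^{5/4}.
\]
So some $s'\in[s-ru^{1/8},s]$ has $|A_{s'}|\le Cr^2u^{9/8}$. This is at most $ur^2/2$ when $u$ is small.

Start from $u=C\delta$ and some $s\in[r/2,r)$ with $|A_s|\le ur^2$. Iterate, halving $u$ each time, until $u<r^{-6/5}$. The radius decreases by at most $Cr\delta^{1/8}\le r/6$ in total, so it stays above $r/3$. At the last step, \eqref{eq-rim} gives $m(A_s)\le Cr^{19/20}+\kappa r$. Hence $\cC^-\cap Q_s$ lies within distance $CK\kappa r<r/12$ of $A_s$, and it misses $Q_{r/4}$.
\end{proof}

\subsection{Upper bound on the right tail}

Take $\delta$ from Lemma~\ref{lem-spike}, and then $\alpha$ from Proposition~\ref{prop-plus}. We now return from the slab to the cylinder.

\begin{lemma}\label{lem-decay}
Let $N$ be large, let $r=\lfloor N/20\rfloor$, and let $y$ be a site above $\Lambda$ with height in $[N/8,3N/4]$. For every field $b\ge\eps_N$, the measure $\P^b_{\Lambda,N}$ satisfies
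\begin{align}
\P\big(\text{the linked component of $y$ leaves }Q_r(y)\big)&\le e^{-cN},\label{eq-arm}\\
\E\big(\sigma_y\mid\text{spins outside }Q_r(y)\big)-\E\sigma_y&\le e^{-cN}.\label{eq-infl}
\end{align}
\end{lemma}

\begin{proof}
Let $\mu$ be a subsequential limit of $\P^\eps_{\Lambda,N}$ as $\Lambda\uparrow\Z^2$. It is a Gibbs measure of the slab, so it dominates $\nu$. Hence Proposition~\ref{prop-plus} holds for $\mu$. Keep the spins $\xi$ outside $Q_r$, and resample the inside in zero field. The resulting measure $\tilde\mu$ is within $C\eps N^3$ of $\mu$ in total variation.

Let $F(\xi)=\tilde\mu(\sigma_y\mid\xi)$ and $r'=\lfloor r/16\rfloor$. Let $O$ be the event that the open cluster of $y$ leaves $Q_{r'}$. By Theorem~\ref{thm-input}(ii),
\[
F(\xi)\le\phi^1_{Q_r}(O)\le\phi(O)+e^{-cN}\qquad\text{for every }\xi .
\]
In the other direction, $\tilde\mu(F)=\tilde\mu(O)-2\tilde\mu(O,\sigma_y=-1)$. Proposition~\ref{prop-plus} and Lemma~\ref{lem-spike}, applied in $Q_{r'}$, bound the last term by $e^{-cN}$. Applied in $Q_r$, they show that the set $\cC^-$ of that cube misses $Q_{r/4}$, except with probability $e^{-cN}$. Given $\xi$ and such a set $\cC^-$, the law of the edges in $Q_{r/4}$ is a mixture of FK measures. So $\tilde\mu(O)\ge\phi(O)-e^{-cN}$, again by Theorem~\ref{thm-input}(ii).

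Together these bounds give $\tilde\mu(|F-\phi(O)|)\le e^{-cN}$. Hence $\cov_\mu(\sigma_y,\sigma_v)\le e^{-cN}$ for all $v\notin Q_r$. By Lemma~\ref{lem-fold}, for such $v$ in the upper half-space,
\begin{equation}\label{eq-ss}
\E^b_{\Lambda,N}\,s_ys_v\le\mu(s_ys_v)\le e^{-cN}.
\end{equation}
Summing over the outer boundary of $Q_r$ proves \eqref{eq-arm}.

For \eqref{eq-infl}, add $a\ge0$ to $b_v$ at the sites $v$ of this outer boundary. As $a\to\infty$, the mean of $\sigma_y$ tends to the largest possible value of the conditional expectation in \eqref{eq-infl}. Its derivative in $a$ is
\[
\sum_v\big(\cov(\sigma_y,\sigma_v)-\cov(\sigma_y,\sigma_{\bar v})\big).
\]
By FKG, \eqref{eq-link} and \eqref{eq-ss}, each term is at most $2e^{-cN}$. Each term is also at most $Ce^{-2a}$. Integrating over $a$ proves \eqref{eq-infl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $E$ be an event of positive probability determined by the spins and edges in $|z|<N/2$. We claim that, for large $N$,
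\begin{equation}\label{eq-transfer}
\P_\Lambda(E)\ge\exp\big(-C|\Lambda|e^{-cN}\big)\,\P^{\eps_N}_{\Lambda,N}(E).
\end{equation}
Start from $\P^{\eps_{2N}}_{\Lambda,2N}$, and add $a\ge0$ to the field on the layer $z=N+\frac12$. As $a\to\infty$, the law in $|z|<N$ tends to $\P^{\eps_{2N}}_{\Lambda,N}$. With $y$ ranging over that layer,
\[
\frac{d}{da}\log\P(E)=\sum_y\big(\E(\sigma_y-\sigma_{\bar y}\mid E)-\E(\sigma_y-\sigma_{\bar y})\big)\le C|\Lambda|\min(e^{-cN},e^{-2a}).
\]
Here we used \eqref{eq-infl}, with $2N$ in place of $N$, and its mirror image. Adding or removing either weak field changes probabilities by a factor at most $\exp(C|\Lambda|N\eps_N)$. Hence
\[
\P_{\Lambda,2N}(E)\ge\exp\big(-C|\Lambda|e^{-cN}\big)\,\P_{\Lambda,N}(E).
\]
Iterating along $N,2N,4N,\dots$ proves \eqref{eq-transfer}.

Let $k$ be large and $N=2k$. If $M\ge k$, then some site $y$ at height $k-\frac12$ has a linked component that leaves $Q_r(y)$. By \eqref{eq-arm} and positive association,
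\[
\P^{\eps_N}_{\Lambda,N}(M<k)\ge(1-e^{-cN})^{|\Lambda|}.
\]
Together with \eqref{eq-transfer}, this proves the first inequality in \eqref{eq-main} for large $k$. Lemma~\ref{lem-energy} covers bounded $k$, and it has already given the second inequality.

For the same $y$, \eqref{eq-infl} and monotonicity give $\E^{\eps_N}_{\Lambda,N}\sigma_y\ge\E^+_\Lambda\sigma_y-e^{-cN}$. Applying \eqref{eq-transfer} to the event $\{\sigma_y=1\}$, we get
\begin{equation}\label{eq-deficit}
\E^+_\Lambda\sigma_y-\E_\Lambda\sigma_y\le C|\Lambda|e^{-ck}.
\end{equation}
Under a monotone coupling of $\P_\Lambda$ and $\P^+_\Lambda$, the spins at $y$ differ with probability equal to half the left side. Also, conditioning on the decreasing event $\cD$ can only lower the probability that $y$ is joined to the boundary. Hence $2\P_\Lambda(y\in\cC^-)$ is at most the left side of \eqref{eq-deficit}. Summing over all sites above a given height proves the bounds on the total variation distance and on $H$.

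These bounds and \eqref{eq-main} give $c\log n\le M_n\le C\log n$ and $H_n\le C\log n$ with probability tending to one. Finally, inspect in turn the $n-1$ columns along one side of the square. By finite energy, each has conditional probability at least $e^{-Ck}$ of containing an open path from the adjacent boundary site at height $-\frac12$ up to height $k+\frac12$, for $k\ge1$. Thus $\P(H_n\le k)\le\exp(-(n-1)e^{-Ck})$, which gives the lower bound on $H_n$.
\end{proof}

\end{document}
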